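# The Macroscopic Statistics of Random Covering Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma_g$ be the fundamental group of a closed orientable surface of genus $g\ge2$, and let $\phi\colon\Gamma_g\to S_n$ be a uniformly random homomorphism. For every $\gamma\ne1$ we determine the limit law of the long cycles of $\phi(\gamma)$. If $\gamma$ is not a proper power, the cycle lengths divided by $n$ converge to the Poisson–Dirichlet distribution. The limits attached to distinct closed geodesics are independent. The curves may intersect themselves and may fill the surface. The proof introduces a first moment method for labelings of an entire random cover of a closed surface.

## 1 Introduction

Throughout, $\Sigma_g$ is a closed orientable hyperbolic surface of genus $g\ge2$, its fundamental group is $\Gamma_g$, and $\phi$ is a uniformly random element of
$$\mathbb X_{g,n}=\mathrm{Hom}(\Gamma_g,S_n).$$
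Thus $\phi$ describes a random $n$-sheeted cover of $\Sigma_g$. Call $\gamma\in\Gamma_g$ a *non-power* if it is neither trivial nor a proper power. A non-power determines a primitive closed geodesic. The cycles of $\phi(\gamma)$ correspond to the closed geodesics above it, and their lengths are the covering degrees.

Magee and Puder [MP23] proved that for a non-power $\gamma$, the expected number of fixed points of $\phi(\gamma^q)$ tends to the number of divisors of $q$. Equivalently, for fixed $k$ the expected number of $k$-cycles of $\phi(\gamma)$ tends to $1/k$, as for a uniform permutation. Cycles of bounded length account for only a bounded number of the $n$ sheets. This paper describes the cycles that account for almost all of them.

### The long cycles

Let $\mathrm{PD}(1)$ be the Poisson–Dirichlet distribution, that is, the limit law of the ranked cycle lengths of a uniform element of $S_n$, divided by $n$.

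**Theorem 1.1.** *Let $\gamma_1,\dots,\gamma_h\in\Gamma_g$ be non-powers, none conjugate to another or to the inverse of another, and let $Q\in\mathbf N$. Let $L_{i,1}\ge L_{i,2}\ge\cdots$ be the cycle lengths of $\phi(\gamma_i)$, padded with zeros. As $n\to\infty$,*
$$\big(L_{i,j}/n,\ L_{i,j}\bmod Q\big)_{i,j}\longrightarrow\big(X_{i,j},U_{i,j}\big)_{i,j}$$
*in finite-dimensional distributions. Here each sequence $(X_{i,j})_j$ has law $\mathrm{PD}(1)$, each $U_{i,j}$ is uniform in $\mathbf Z/Q$, and these $h$ sequences and all the $U_{i,j}$ are independent.*

For example, for any primitive closed geodesic, the longest lift has expected degree $(0.6243\ldots+o(1))n$. One lift passes through more than half of the sheets with probability tending to $\log2$.

A cycle of length $L$ splits into $\gcd(L,q)$ equal cycles in the $q$-th power. So the theorem covers every non-trivial element, and gives the following macroscopic counterpart of the result of Magee and Puder.

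**Corollary 1.2.** *Let $\gamma=\gamma_0^q$ with $\gamma_0$ a non-power. For $d\mid q$, let $w_d$ be the proportion of $z\in\mathbf Z/q$ with $\gcd(z,q)=d$. For $0<x<y$, the expected number of cycles of $\phi(\gamma)$ with length in $[xn,yn]$ tends to*
$$\sum_{d\mid q}d\,w_d\int_x^y\mathbf 1_{\{u\le1/d\}}\frac{du}u.$$

There is also a deterministic consequence.

**Corollary 1.3.** *Assign a non-increasing probability vector to each of finitely many distinct primitive closed geodesics, and let $\theta>0$. For every large $n$ there is a connected $n$-sheeted cover in which the ranked degrees of the lifts of each geodesic, divided by $n$, are within $\theta$ of the assigned vector in $\ell^1$.*

We obtain no rate of convergence, and no limit law at intermediate lengths such as $\sqrt n$. In particular, we do not prove that $\phi(\gamma)$ is close in total variation to a uniform element of $S_n$ or $A_n$.

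### 1.1 Related works I: Short cycles

The prototype is Nica's theorem on the short cycles of a word in independent uniform permutations [Nic94]. For surface groups, [MP23] was followed by limit laws and independence results for cycles of bounded length [PZ24, Mao23]; see also [Cas26]. Estimates that are uniform in $\gamma$ led to spectral gaps [MNP22] and to strong convergence [MPvH25]. These methods count subcomplexes of the cover whose size is at most a small power of $n$. A cycle in Theorem 1.1 occupies a positive proportion of the cover.

### 1.2 Related works II: Poisson–Dirichlet laws

For one simple closed curve, Theorem 1.1 follows from the character formula of Frobenius, as in Garion and Shalev's work on commutators [GS09]. Gamburd [Gam06] and Chmutov and Pittel [CP16] used characters to prove Poisson–Dirichlet laws for surfaces glued at random from polygons. These arguments rely on exact formulas that are not available for a general curve.

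Our last step recognizes $\mathrm{PD}(1)$ by its behavior under a random transposition. This idea comes from the study of the split-merge chain [Tsi99, DMZZ04, Sch05].

### 1.3 Related works III: Entropy inequalities

For a random action of a free group, the expected number of labelings with given local statistics is explicit. This underlies Bowen's $f$-invariant [Bow10] and the inequalities of Backhausz and Szegedy [BS18]. Section 3 is modeled on these first moment arguments. They use the independence of the generators, and Proposition 3.3 is our replacement for it.

### 1.4 Structure of the proof and its difficulties

We would like to multiply $\phi(\gamma)$ by a random transposition. Exchanging the endpoints of two edges of the cover breaks the surface relation. Instead we cut along two closed lifts of a curve of length about $\log n$ and reglue them crosswise. This changes $\phi(\gamma)$ by about $\log n$ dependent transpositions. The task is to show that one of them is uniformly placed relative to the permutation obtained by performing all the others.

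To do so, we cut the lifts of $\gamma$ into long intervals and label each point by its interval. Section 3 shows that, away from one handle, this labeling avoids any prescribed event that is almost exponentially unlikely for independent labels. The handle has to be chosen in a special way, which is done in §2.

The event we need concerns an average of functions of $\log n$ labels. Direct concentration inequalities give only $\exp(-cn/\log^2n)$, which is too weak. In §4 we improve this by restricting to curves that avoid a random sparse set of edges. Section 5 combines the two estimates.

### 1.5 Notation

Fix $g$, the $\gamma_i$ and $Q$. Constants $c,C>0$ and implied constants may depend on them, and $n$ is always large. "A.a.s." means with probability tending to $1$. Permutations are composed from right to left, and $H$ denotes Shannon entropy. We use the parameters
$$r=\lceil(\log\log n)^2\rceil,\qquad M=\lceil e^{(\log\log n)^3}\rceil,\qquad R=\lceil(\log n)^{1/2}\rceil,$$
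$$\delta=(\log n)^{-1/3},\qquad\eta=(\log n)^{-1/4},\qquad\beta=(\log n)^{-1/10},\qquad\varepsilon=(\log n)^{-1/30}.$$

## 2 Cutting off a thin handle

### 2.1 The choice of handle

**Lemma 2.1.** *There is a simple closed curve $\partial$ separating $\Sigma_g$ into a one-holed torus $T$ and a surface $S$, with trivalent spines $\Theta\subset T$ and $Z\subset S$, and there are representatives of the $\gamma_i$, such that:*

1. *Each $\gamma_i$ crosses $\partial$. Each segment of $\gamma_i$ between consecutive crossings meets $\Theta\cup Z$ exactly once, crossing an edge.*
2. *In the universal cover, no lift of a $\gamma_i$ crosses a lift of $\partial$ twice.*

*Proof.* Start with geodesic representatives, and let $D$ bound their lengths. We use two standard facts [FLP12]. There is a measured geodesic lamination $\lambda$ whose complementary regions are ideal triangles, and every mapping class group orbit is dense in the space of projective measured laminations.

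Choose simple closed geodesics $\partial_m$, each bounding a one-holed torus, converging projectively to $\lambda$. Every Hausdorff limit contains $\lambda$, and so equals $\lambda$ by maximality. Each $\gamma_i$ crosses $\lambda$, hence crosses $\partial_m$ for large $m$.

We claim that for large $m$, no complementary component of the lifts of $\partial_m$ in $\mathbb H^2$ has four boundary lines meeting one ball of radius $D$. Otherwise, translating and passing to a limit gives four disjoint open half-planes bounded by leaves of the lifted lamination. No leaf has two of them on each side, since nearby lifts of $\partial_m$ would then separate the original four lines.

Enlarge each half-plane to the largest one that is bounded by a leaf and misses the other three. The enlarged half-planes are disjoint, and no leaf separates any two of their boundary lines. These four lines therefore bound one complementary region of the lamination, a contradiction.

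Take $\partial=\partial_m$ with $m$ large. Each segment of a $\gamma_i$ in $S$ or $T$ is homotopic, with endpoints sliding on $\partial$, to an orthogeodesic. If two lifted orthogeodesics crossed, they would end on four interlaced boundary lines. The corresponding lifted segments would then cross too, contradicting the claim.

So the orthogeodesics are simple, and pairwise disjoint or equal. Complete them to decompositions of $S$ and $T$ into hexagons, and let $Z$ and $\Theta$ be the dual graphs. A homotopy within $S$ and $T$ gives (1). Property (2) holds for geodesics and is unaffected. ∎

### 2.2 Strands and gluings

Put the base point on $\partial$. Let $\psi$ be the restriction of $\phi$ to $\pi_1S$, with associated covers $S_\psi\to S$ and $Z_\psi\to Z$.

The segments of the $\gamma_i$ in $S$ are called *arcs*, and their lifts to $S_\psi$ are called *strands*. Let $m_i$ be the number of arcs of $\gamma_i$. Choose one of them, and call its $n$ lifts the *base strands* of $\gamma_i$.

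Let $\pi=\pi_\phi$ send each strand to the next one along the lifted curve. Its first return map to the base strands of $\gamma_i$ has the cycle type of $\phi(\gamma_i)$. The *degree* of a cycle of $\pi$ is its number of base strands.

The graph $\Theta$ is a theta graph. The retraction onto it divides $\partial$ into six intervals, numbered cyclically by $\mathbf Z/6$, and identifies interval $j$ with interval $j+3$ in the opposite direction. After sliding endpoints along $\partial$, each segment in $T$ runs straight across an edge of $\Theta$.

The $6n$ lifts of these intervals to $\partial S_\psi$ are called *sides*, and each has a *type* in $\mathbf Z/6$. Let $s$ send a side to the next one along the boundary. Extensions of $\psi$ to $\Gamma_g$ correspond bijectively to *gluings*. These are the involutions $\iota$ of the sides that add $3$ to the type and satisfy
$$(\iota s)^3=1.\tag{2.1}$$
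The equation says that three edges meet at each vertex. Given $\psi$, the gluing of $\phi$ is uniform.

### 2.3 Typical covers of the two pieces

Let $Z_\psi^{(2)}$ be the cover of $Z$ given by the action on ordered pairs of distinct points. Let $B$ be its non-backtracking operator, acting on functions on directed edges. A function is *new* if it sums to zero over each fiber. For a suitable constant $C$, call $\psi$ *good* if:

- **G1.** The norm of $(B/2)^j$ on new functions is at most $C(3/4)^j$ for all $j$.
- **G2.** $Z_\psi$ has at most $n^{1/4}$ cycles of length at most $(\log n)^{2/3}$.
- **G3.** $\partial S_\psi$ has at most $\sqrt n$ components, and there are at least $n!$ gluings.

**Lemma 2.2.** *Each of the restrictions of $\phi$ to $\pi_1S$ and $\pi_1T$ is within $o(1)$ of uniform in total variation. A.a.s. $\psi$ is good.*

*Proof.* By the formula of Frobenius, $\kappa\in S_n$ is a product of $j$ commutators in $(n!)^{2j-1}F_j(\kappa)$ ways, where $F_j=\sum_\chi\chi/\chi(1)^{2j-1}$. The trivial and sign characters contribute $2\cdot\mathbf 1_{A_n}$. The sum of $\chi(1)^{-2}$ over the other characters tends to zero [LS04].

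By orthogonality, $F_j-2\cdot\mathbf 1_{A_n}\to0$ in $L^2$ of the uniform probability measure. Hence $F_1$, $F_{g-1}$ and $F_1F_{g-1}/2$ are all within $o(1)$ of $2\cdot\mathbf 1_{A_n}$ in $L^1$. The monodromy of $\partial$ has density proportional to $F_1F_{g-1}$, and given this monodromy the two restrictions are uniform. This proves the first assertion and G3.

For uniform $\psi$, the expected number of cycles of length $j\le\log n$ is $O(2^j)$, which gives G2.

For G1 we use the theorem of Bordenave and Collins on tensor squares [BC19]. For independent uniform permutations acting on mean-zero functions on ordered pairs of distinct points, the norm of any fixed matrix-coefficient polynomial converges in probability to its norm in the regular representation of the free group. On the trivalent tree, $\|B^j\|=O(j2^{j/2})$. So for a large fixed $j$, a.a.s. $B^j$ has norm at most $(3/2)^j$ on new functions. Submultiplicativity gives G1. ∎

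## 3 Labelings carried by a random cover

### 3.1 Statement

Let
$$\mathcal A=\{1,\dots,7hM\}\times(\mathbf Z/Q\cup\{*\}).$$
Let $\vartheta$ be the permutation of $\mathcal A$ that adds $1$ to the second coordinate, with $*+1=*$. A *labeling* is a map $f$ from the strands to $\mathcal A$. It is *carried* by a gluing if, for all but $\sqrt n$ strands $a$,
$$f(\pi a)=\begin{cases}\vartheta f(a)&\text{if }\pi a\text{ is a base strand},\\ f(a)&\text{otherwise}.\end{cases}$$

We say that $f$ has *frequencies* $\mu=(\mu_1,\dots,\mu_h)$ if, for each arc of each $\gamma_i$, the labels of its lifts have empirical distribution $\mu_i$. Let $\mathbb P_\mu$ be the law under which strands receive independent labels with these distributions. A labeling with frequencies $\mu$ has $\mathbb P_\mu$-probability $e^{-nH_\mu}$, where
$$H_\mu=\sum_im_iH(\mu_i).$$

**Theorem 3.1.** *For each good $\psi$ and each $\mu$, let $\mathcal B(\psi,\mu)$ be a set of labelings with $\mathbb P_\mu(\mathcal B(\psi,\mu))\le e^{-\beta n}$. Then a.a.s., for every $\mu$, the gluing of $\phi$ carries no labeling in $\mathcal B(\psi,\mu)$ with frequencies $\mu$.*

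Fix a good $\psi$ for the rest of this section. The *color* $c(p)$ of a side $p$ is the tuple of labels at the strand endpoints on $p$. We apply $\vartheta$ to the label at a terminal endpoint that precedes a base strand. The tuple is indexed by the crossings of the curves with the corresponding edge of $\Theta$. If $\iota$ carries $f$, then $c(p)=c(\iota p)$ for all but $\sqrt n$ pairs of sides.

Let $K$ be the number of possible colors. Then $\log K=O((\log\log n)^3)$, so $K^{O(R)}=n^{o(1)}$.

The *profile* of $f$ consists of the six empirical distributions of the colors of three consecutive sides, one for each initial type. There are $\exp(n^{o(1)})$ profiles. For $t=1,2,3$, let $H_t$ be the entropy of the colors of $t$ consecutive sides, averaged over the six initial types.

### 3.2 Counting gluings

Define permutations of the sides of types $1$ and $4$, respectively, by
$$A=s\iota s^2,\qquad V=s^{-2}\iota s^{-1}.$$
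Both are determined by the pairing of types $0$ and $3$. From (2.1), for $p$ of type $1$,
$$\iota Ap=V\iota p=s^{-1}\iota sp.\tag{3.1}$$
Geometrically, $A$ and $V$ run along the two banks of the lifts of a simple closed curve in $\Theta$.

Take an enumeration $p_1,\dots,p_n$ of the sides of type $1$. Put $q_i=\iota p_i$ and $m=\lfloor\delta n\rfloor$.

- An index $i$ is a *break* if $i=n$ or $p_{i+1}\ne Ap_i$.
- It is a *cut* if it is a break, or if $s^3p_i=q_j$ for some $j>n-m$.

Dividing $1,\dots,n$ after each cut produces *blocks*.

Call $\iota$ *scattered* if some enumeration has at most $\sqrt n$ breaks and at most $\delta n$ indices in blocks longer than $R$, and the same holds after each cyclic renumbering of the six types.

**Lemma 3.2.** *A.a.s. the gluing of $\phi$ is scattered.*

*Proof.* The property depends only on the isomorphism class of the cover of $\Theta$. By Lemma 2.2 we may build that cover from three independent uniform matchings, one for each edge.

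By (3.1), $A$ is also determined by the two matchings for the edges of types $1,4$ and $2,5$. It is a uniform permutation, so a.a.s. it has at most $\sqrt n$ cycles. Condition on these two matchings and list the cycles one after another.

The map $p\mapsto\iota s^3p$ uses the third matching exactly once, so it is conditionally uniform. Hence the indices $i$ with $s^3p_i\in\{q_j:j>n-m\}$ form a uniform $m$-element subset. A given index lies in a block longer than $R$ with probability $O(e^{-c\delta R})=o(\delta)$. Apply Markov's inequality, and repeat for each renumbering. ∎

**Proposition 3.3.** *A labeling is carried by at most $n!\,e^{-nH_3+\eta n}$ scattered gluings.*

*Proof.* Renumber the types so that the triple $(c(s^{-1}p),c(p),c(sp))$, with $p$ of type $1$, has empirical entropy at least $H_3$. Let $n_t$ be the number of such $p$ with triple $t$. We encode each scattered gluing that carries $f$.

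Choose an enumeration as in the definition, and put $y_i=(c(p_i),c(sp_i))$. The *word* of a block is its sequence of $y_i$'s. Sort the blocks by their words in some fixed order, keeping blocks with equal words in their original order. Concatenating the sorted blocks gives a new enumeration $u_1,\dots,u_n$ of the sides of type $1$.

Record the following auxiliary data.

1. The cuts, the breaks, and $q_1$. For each break $i$, the sides $p_i$, $Ap_i$ and, if $i<n$, $q_{i+1}$.
2. The multiset of words of the blocks.
3. The position $i$ and the color $c(s^{-1}u_i)$, whenever $u_i$ starts a block or $c(s^{-1}u_i)\ne c(s^2u_{i-1})$.
4. The index $i$ and the value $y_i$, whenever $i>n-m$ or $y_i\ne(c(q_i),c(sVq_i))$.

Inside a block, $s^{-1}u_i$ is glued to $s^2u_{i-1}$. By (3.1), $sp_i$ is glued to $sVq_i$. So items 3 and 4 have $O(\delta n)$ entries. In item 2, the words of length at most $R$ are described by $n^{o(1)}$ multiplicities, and the longer words have at most $\delta n$ letters in total. Altogether the auxiliary data take at most
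$$\exp\big(O(\delta n(\log K+\log\delta^{-1}))\big)\le e^{\eta n/2}$$
values.

Fix these data. Item 2 determines the block boundaries in the sorted list, and all the pairs $(c(u_i),c(su_i))$. Item 3 and $u_{i-1}$ determine $c(s^{-1}u_i)$. So when $u_1,u_2,\dots$ are chosen in turn, each must be an unused side with a known triple. Along every complete list, the product of the numbers of available choices is $\prod_tn_t!$. The number of possible lists is therefore at most
$$\prod_tn_t!\le n!\,e^{-nH_3}(n+1)^{K^3}.$$

It remains to recover $\iota$ from the list and the data. The list and item 1 give $\iota(s^2p)=s^{-1}Ap$ for every $p$ of type $1$, except possibly when $s^3p=q_j$ with $j>n-m$. In other words, $\iota(s^{-1}q_j)$, and so $Vq_j$, can be computed from $q_j$ whenever $j\le n-m$. Away from breaks, $q_{j+1}=Vq_j$. Starting from $q_1$, we therefore find $q_j$ and $Vq_j$ for all $j\le n-m$.

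With item 4 this gives $y_1,\dots,y_n$. Since the cuts are known, we know the word of each block in the original order. We can thus undo the sorting and recover $p_1,\dots,p_n$.

This determines $A$, hence the pairing of types $0$ and $3$, hence $V$ and all the $q_i$. Finally, $\iota p_i=q_i$ and $\iota sp_i=sVq_i$. ∎

### 3.3 Counting labelings

We use Finner's inequality [Fin92] in the following form, which is an iteration of Cauchy–Schwarz. Suppose that $F_\alpha\ge0$ are functions of subsets of a finite family of variables, and that each variable belongs to exactly two of these subsets. Then
$$\sum\prod_\alpha F_\alpha^{1/2}\le\prod_\alpha\Big(\sum F_\alpha\Big)^{1/2},\tag{3.2}$$
where each sum runs over the variables of its summand.

Call a strand *exceptional* if the edge of $Z_\psi$ that it crosses is within distance $CR$ of a cycle of length at most $CR$, for a large constant $C$. By G2, at most $\sqrt n$ strands are exceptional. Fixing their labels costs a factor $e^{o(\eta n)}$.

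**Proposition 3.4.** *Suppose that a profile is shared by at least $e^{nH_3-2\eta n}$ labelings, one of which has frequencies $\mu$ and is carried by a gluing. Then*
$$H_3\ge H_\mu-(\log n)^{-1/9}.$$

*Proof.* Let $N$ be the number of labelings with this profile.

*Step 1: consecutive sides are nearly independent.* By G3, we can divide the boundary into $O(n/R)$ runs of at most $R$ consecutive sides. A non-exceptional strand has its endpoints in two different runs.

For each run $\alpha$, let $F_\alpha$ be the following probability law on its colorings. The first two colors are uniform. Each later color has the conditional law, given the previous two, that is prescribed by the profile. A labeling with our profile satisfies
$$\prod_\alpha F_\alpha\ge e^{-6n(H_3-H_2)}K^{-O(n/R)}.$$
Fixing the exceptional labels and applying (3.2) gives $N\le e^{3n(H_3-H_2)+\eta n}$. Hence
$$3(H_3-H_2)\ge H_3-3\eta.$$
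The three numbers $H_1\ge H_2-H_1\ge H_3-H_2$ sum to $H_3$. So the first exceeds the last by at most $3\eta$, and
$$H_3\ge3H_1-6\eta.\tag{3.3}$$

*Step 2: bundles are nearly independent.* Divide the strand endpoints on a side into *bundles*. Two endpoints are in the same bundle if, in the universal cover of $S$, their strands also have their other endpoints on a common side.

Let $\nu_j$ be the distribution of colors of type $j$, and let $\nu_j'$ be the product of its marginals on the bundles. Put
$$\alpha_j=\sum_x\sqrt{\nu_j(x)\nu_j'(x)}\le1.$$
Choose a set $P$ of at least $cn$ sides of type $j$ that meet no exceptional strand, no two of which are connected by a path of at most two strands. This is possible because each side meets boundedly many strands. We have
$$Ne^{-3nH_1}\le\sum_f\prod_p\nu_{\mathrm{type}(p)}(c(p))^{1/2},$$
where the sum is over all labelings and the product is over all sides.

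Fix the exceptional labels and the colors of the sides in $P$, and apply (3.2) to the remaining variables. A side outside $P$ that is joined to $P$ is joined to it by exactly one bundle. Its factor on the right of (3.2) is at most the square root of the marginal probability of that bundle's labels. This marginal is the same whichever end of the bundle is used to compute it. Every other side outside $P$ contributes at most $1$.

Summing over the colors in $P$ and over the exceptional labels yields
$$Ne^{-3nH_1}\le e^{o(\eta n)}\alpha_j^{cn}.$$
By (3.3) the left side is at least $e^{-8\eta n}$. So $1-\alpha_j=O(\eta)$, and
$$\|\nu_j-\nu_j'\|_{\mathrm{TV}}=O(\sqrt\eta).\tag{3.4}$$

*Step 3: all labels on a side are nearly independent.* In the universal cover of $\Sigma_g$, consider the lifts of the curves through one side, heading into a lift of $S$. They separate into bundles. The members of one bundle cross the same lifted edge of $\Theta$, separate into bundles again, and so on.

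By Lemma 2.1(2) and the hypothesis on the $\gamma_i$, these lifts follow distinct axes. Distinct axes of a cocompact Fuchsian group are never asymptotic. Up to translation there are finitely many pairs of lifts to consider, so all are separated after a bounded number of steps.

At each separation apply (3.4). At each crossing of $\Theta$ use $\|\nu_j-\nu_{j+3}\|_{\mathrm{TV}}\le n^{-1/2}$, which holds because a labeling with this profile is carried. By induction on the number of steps, $\nu_j$ is within $O(\sqrt\eta)$ of the product of its single-label marginals.

The curve $\gamma_i$ contributes $2m_i$ such marginals over the six types, each of entropy $H(\mu_i)$. Continuity of entropy gives
$$3H_1\ge H_\mu-O\big(\sqrt\eta\,\log(K/\eta)\big).$$
Since $\sqrt\eta=(\log n)^{-1/8}$, this and (3.3) prove the proposition. ∎

*Proof of Theorem 3.1.* Fix $\mu$ and a profile. We count the scattered gluings that carry some $f\in\mathcal B(\psi,\mu)$ with these frequencies and this profile.

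If fewer than $e^{nH_3-2\eta n}$ labelings have the profile, Proposition 3.3 bounds the count by $n!\,e^{-\eta n}$.

Otherwise, either the count is zero or Proposition 3.4 applies. At most $e^{nH_\mu-\beta n}$ elements of $\mathcal B(\psi,\mu)$ have frequencies $\mu$, so the count is at most
$$n!\exp\big(-\beta n+n(\log n)^{-1/9}+\eta n\big)\le n!\,e^{-\eta n}.$$

There are $\exp(n^{o(1)})$ choices of $\mu$ and the profile, while by G3 there are at least $n!$ gluings. Lemmas 2.2 and 3.2 complete the proof. ∎

## 4 Exchanges along double loops

In this section we fix one curve $\gamma_i$. Let $e_0$ be the edge of $Z$ crossed by its base arc, with a chosen direction.

### 4.1 Double loops

The non-backtracking walk on the finite trivalent graph $Z$ is irreducible. Let $\ell$ be the least multiple of its period exceeding $30\log n$. Let $N_\ell$ be the number of cyclically non-backtracking closed paths of length $\ell$ starting with $e_0$. Then $N_\ell\ge c2^\ell$.

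A *double loop* $D$ is an ordered pair of closed lifts of one such path to $Z_\psi$, which are embedded and disjoint. Their first edges are the *marked edges*. The base strands $a,b$ of $\gamma_i$ crossing these edges are the *marked strands*.

**Lemma 4.1.** *Let $\psi$ be good. There are $(1+o(1))N_\ell$ double loops, and a uniform one has the following properties.*

1. *The pair $(a,b)$ is within $o(1)$ in total variation of two independent uniform base strands of $\gamma_i$.*
2. *Let $U,U'$ be sets of edges. A specified edge of $D$ lies in $U$ with probability $O(|U|/n)$. Two specified edges of one loop, at cyclic distance $t$, lie in $U$ and $U'$ with probability*
$$O\Big(\frac{|U||U'|}{n^2}+\Big(\frac34\Big)^t\frac{\sqrt{|U||U'|}}n\Big).\tag{4.1}$$
*For edges on different loops the second term may be omitted.*

*Proof.* First allow all closed non-backtracking paths of length $\ell$ in $Z_\psi^{(2)}$ that start above $e_0$. By G1, the number with a given first edge is
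$$\frac{N_\ell}{n(n-1)}+O\big((3/2)^\ell\big)=(1+o(1))\frac{N_\ell}{n^2}.$$
Also by G1, the entries of $B^j$ are $O(2^j/n^2)$ for $j\ge\ell/2$. So any segment of at most $\ell/2$ steps of a uniform closed path has bounded density with respect to the stationary non-backtracking walk on $Z_\psi^{(2)}$.

For the stationary walk, (4.1) follows from G1 applied to functions of one coordinate. Given the whole trajectory of one coordinate, the other is at each time uniform among $n-1$ edges. This gives the assertion about different loops.

It remains to see that almost all these closed paths are double loops. A self-intersection at cyclic distance at most $r$ requires a visit to a cycle of length at most $r$. By G2 this has probability $O(\ell rn^{-3/4})$. For other intersections, take $U=U'$ to be the set of edges at a vertex and sum over vertices. The total probability is $O(\ell^2(1/n+(3/4)^r))=o(1)$. ∎

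The two loops of $D$ have disjoint annular neighborhoods that are isomorphic over $S$. Cut along the loops, and glue the left bank of each to the right bank of the other. This gives a new cover of $S$ with the same boundary. Keeping the cover of $T$ gives an element $\phi^D\in\mathbb X_{g,n}$.

Name each strand by its initial endpoint, and order the two new loops according to the banks from which the marked strands arrive. The exchange is then an involution on pairs $(\phi,D)$, and it preserves $(a,b)$.

Each strand crosses $Z_\psi$ exactly once. So the strands crossing $D$ come in pairs lying over the same arc, and the exchange swaps the terminal endpoints within each pair. Thus
$$\pi_{\phi^D}=\pi_D^\circ\circ(a\ b),\qquad\pi_D^\circ:=\pi_\phi\circ\tau_D,\tag{4.2}$$
where $\tau_D$ is a product of disjoint transpositions that fixes $a$ and $b$. It depends only on $\psi$ and $D$.

From now on, $\phi$ is uniform and, given $\phi$, $D$ is a uniform double loop. We ignore the event that $\psi$ is not good.

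**Lemma 4.2.** *The law of $(\phi^D,a,b)$ is within $o(1)$ in total variation of that of a uniform homomorphism with two independent uniform base strands of $\gamma_i$.*

*Proof.* Give $\phi$ the weight $W(\phi)$ obtained by choosing $\psi$ uniformly and then choosing a uniform extension, if one exists. By Lemma 2.2, $W$ is within $o(1)$ of the uniform measure. It depends only on the boundary monodromy. So the measure giving each pair $(\phi,D)$ mass $W(\phi)/N_\ell$ is invariant under the exchange.

Two disjoint $\ell$-cycles form a graph with $2\ell$ vertices and $2\ell$ edges. The expected number of its embedded lifts to a uniform cover of $Z$ is a ratio of falling factorials equal to $1+O(\ell^2/n)$. Our measure therefore has total mass at most $1+o(1)$.

By Lemma 4.1, its restriction to good $\psi$ is within $o(1)$ of the law of $(\phi,D)$. Hence that law is invariant under the exchange up to $o(1)$. Now use Lemma 4.1(1). ∎

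### 4.2 A large deviation estimate

**Proposition 4.3.** *Let $\psi$ be good and fix $\theta>0$. Let $\Phi(D,f)\in[-1,1]$ depend on $f$ only through the labels of strands crossing $D$. Suppose that, for every $D$ and all values of the other labels, $\Phi$ has mean zero when $f(a)$ and $f(b)$ are sampled independently from $\mu_i$. Then, uniformly in $\psi$, $\mu$ and $\Phi$,*
$$\mathbb P_\mu\big(|\mathbb E_D\Phi(D,f)|>\theta\big)\le4\exp(-c\theta^2\varepsilon^2n).$$

*Proof.* We use symmetrization, in the spirit of [VC71]. Let $E$ contain each edge of $Z_\psi$ independently with probability $\varepsilon$. Put
$$w_E(D)=\frac{\mathbf 1\{E\cap D\text{ consists of the two marked edges}\}}{\varepsilon^2(1-\varepsilon)^{2\ell-2}},\qquad\Psi_E(f)=\mathbb E_D\big[w_E(D)\Phi(D,f)\big].$$
Then $\mathbb E_Ew_E(D)=1$. If $D$ and $D'$ share $j$ edges, then
$$\mathbb E_E\big[w_E(D)w_E(D')\big]\le\varepsilon^{-2}(1-\varepsilon)^{-j}=n^{o(1)},\tag{4.3}$$
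and for $j=0$ the two weights are independent.

Two independent double loops share an edge with probability $O(\ell^2/n)$. So for each $f$, the random variable $\Psi_E(f)$ has mean $\mathbb E_D\Phi(D,f)$ and variance at most $n^{-1+o(1)}$.

For an edge $e$, put $\Delta_e=2\,\mathbb E_D[w_E(D)\mathbf 1\{e\text{ is marked}\}]$. We claim that
$$\mathbb E_E\sum_e\Delta_e^2\le\frac C{\varepsilon^2n}.\tag{4.4}$$
Fix $D$ and a marked edge $e$ of $D$. Suppose that $e$ is also marked in $D'$. Let $t$ be the largest cyclic distance from the initial position at which either loop of $D'$ uses an edge of $D$. Then $j\le4t+2$.

By Lemma 4.1(2), the event that $e$ is marked in $D'$ has probability $O(1/n)$. Its intersection with a specified value of $t$ has probability $O(\ell n^{-2}+\ell(3/4)^t/n)$. Therefore
$$\mathbb E_{D'}\big[\mathbf 1\{e\text{ is marked in }D'\}(1-\varepsilon)^{-j}\big]\le\frac Cn(1-\varepsilon)^{-4r-2}+C\ell\sum_{r<t\le\ell/2}\frac{n^{-2}+(3/4)^t/n}{(1-\varepsilon)^{4t+2}}\le\frac Cn.$$
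With (4.3), this proves (4.4).

Call $E$ *regular* if $\sum_e\Delta_e^2$ is at most four times the bound in (4.4). This has probability at least $3/4$. If $|\mathbb E_D\Phi(D,f)|>\theta$, then with probability at least $1/2$ the set $E$ is regular and $|\Psi_E(f)|>\theta/2$. By Fubini's theorem, the probability in the proposition is at most
$$2\max_{E\text{ regular}}\mathbb P_\mu\big(|\Psi_E(f)|>\theta/2\big).$$

Fix a regular $E$. Condition on all labels except those of the base strands of $\gamma_i$ that cross $E$. When $w_E(D)\ne0$, the only remaining variables in $\Phi(D,f)$ are $f(a)$ and $f(b)$. So $\Psi_E$ has conditional mean zero. Changing the label at $e$ changes $\Psi_E$ by at most $\Delta_e$. The bounded differences inequality [McD89] bounds the last probability by $2\exp(-\theta^2/(2\sum_e\Delta_e^2))$, as required. ∎

## 5 Proofs of the main results

### 5.1 First returns

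Let $\varpi$ be a permutation of the strands and $F$ a set of strands. The *first return* $\mathrm{ret}_F(\varpi)$ assigns two things to each $x\in F$:

- the first element $x'$ of $F$ in the sequence $\varpi x,\varpi^2x,\dots$;
- the number of base strands among $\varpi x,\dots,x'$, modulo $Q$, which we call the *decoration*.

The first return to $F$ determines the first return to any subset of $F$. If $\tau$ is supported in $F$, then
$$\mathrm{ret}_F(\varpi\tau)=\mathrm{ret}_F(\varpi)\circ\tau.\tag{5.1}$$

Fix $k\ge3$. A *sample* consists of $k$ independent uniform base strands of each curve. They are a.a.s. distinct. The first return to a sample is an element of $\mathcal W_k^h$, where $\mathcal W_k=\mathbf Z/Q\wr S_k$.

Let $p_n$ be the law of this element for $\pi_\phi$. Fix $i$ as in §4, and let $p_n^\circ$ be its law for $\pi_D^\circ$.

Both laws are class functions up to $o(1)$. Indeed, the sample points of each curve are exchangeable. Moreover, moving one sample point to the next base strand on its cycle preserves the law of the sample. Outside an event of probability $O(k/n)$, this move conjugates the first return by a generator of the corresponding factor $\mathbf Z/Q$.

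Let $\tau_0\in\mathcal W_k^h$ be the transposition $(1\ 2)$ in the $i$-th factor.

**Proposition 5.1.** *For every $w\in\mathcal W_k^h$, we have $p_n(w\tau_0)=p_n^\circ(w)+o(1)$.*

*Proof.* The *marked sample* is obtained from a sample by replacing its first two strands of $\gamma_i$ with $a,b$. By Lemma 4.2, (4.2) and (5.1), the first return of $\pi_D^\circ$ to the marked sample equals $w$ with probability $p_n(w\tau_0)+o(1)$. We must show that this probability changes by $o(1)$ if the ordinary sample is used instead.

*Step 1: a labeling.* Choose a base strand as the origin of each cycle of $\pi_\phi$. Divide the cycle into *periods*, each starting at a base strand, and number them from the origin. Order all strands by listing the cycles one after another, each from its origin.

For each curve, we group its periods into at most $7M$ *cells*, each containing at most $n/M$ periods.

- A cycle of degree greater than $n/2M$ is cut into intervals, which are cells. At most $4M$ such cells are needed in total. A strand in one of them is labeled by its cell and the number of its period modulo $Q$.
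- The other cycles are grouped, without being cut, into at most $2M+Q$ cells. Cycles in one cell have the same degree modulo $Q$. Their strands are labeled by their cell and the symbol $*$.

This labeling $f_\phi$ is carried by the gluing of $\phi$, since the rule fails only at the ends of the interval cells. It has some frequencies $\mu$, under which each cell has mass at most $1/M$. From now on we consider only such $\mu$.

Call two strands *near* if they cross edges of $Z_\psi$ at distance at most $r$. The nearness graph has maximum degree $d=O(2^r)$. For a labeling $f$, call a strand *crowded* if it is near another strand with the same cell.

If more than $2\beta n$ strands are crowded, the nearness graph contains a forest with $j=\lceil\beta n\rceil$ edges, each joining two strands with the same cell. Under $\mathbb P_\mu$ this has probability at most
$$\binom{Cdn}{j}M^{-j}\le e^{-2\beta n}.$$
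By Theorem 3.1, a.a.s. $f_\phi$ has at most $2\beta n$ crowded strands.

*Step 2: auxiliary data.* Let $\xi$ record:

1. for each long cycle, its cells in order and its degree modulo $Q$, and for each other cell, the common residue of the degrees of its cycles;
2. the set of crowded strands, and their period numbers modulo $Q$;
3. for every two crowded strands that are near, which comes first and whether they lie in the same cycle.

Item 1 has $\exp(n^{o(1)})$ possible values. The orders in item 3 form an acyclic orientation of a graph, and such an orientation is determined by its out-degrees. The same-cycle relation in item 3 is determined by a spanning forest. So each of these two takes at most $(d+1)^{2\beta n}$ values. Given $\psi$, the number of possible $\xi$ is therefore at most
$$\exp(O(\beta rn)).\tag{5.2}$$

Suppose that in a set $F$ of strands, any two with the same cell are near. Then $\xi$ and the labels on $F$ determine the cycles, cyclic orders and period residues of its elements, and hence $\mathrm{ret}_F(\pi_\phi)$. For a strand that is alone in its cell within $F$, this computation uses only its label.

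Let $F$ consist of the strands crossing $D$ together with a sample. We claim that a.a.s. the condition above holds, and that $a$, $b$ and the sample strands are alone in their cells.

Apply Lemma 4.1(2) to the set of edges crossed by the strands of one cell, and sum over cells. Two strands of $D$ on different loops, or at cyclic distance more than $r$, share a cell with total probability
$$O\big(\ell^2(M^{-1}+(3/4)^r)\big)=o(1).$$
A marked strand is crowded with probability $O(\beta)$. A sample strand shares its cell with another element of $F$ with probability $O_k(\ell/M)$. This proves the claim.

*Step 3: the test function.* Given $\xi$, $D$, a labeling $f$, and a list $y$ of $hk$ labels, define $\Lambda_\xi(D,f,y)\in\mathcal W_k^h$ as follows. Use the computation in Step 2 to find the first return to the unmarked strands of $D$ together with $hk$ further base strands having labels $y$. Compose with $\tau_D$, and take the first return to the latter strands. If the computation is inapplicable or inconsistent, let $\Lambda_\xi$ be the identity.

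The function $\Lambda_\xi$ does not use $f(a)$ or $f(b)$. Let $y$ consist of independent labels with the laws given by $\mu$. Let $y^f$ be obtained by replacing its first two labels for $\gamma_i$ with $f(a),f(b)$. Put
$$\Phi_\xi(D,f)=\mathbb P_y\big(\Lambda_\xi(D,f,y^f)=w\big)-\mathbb P_y\big(\Lambda_\xi(D,f,y)=w\big).$$
This satisfies the hypotheses of Proposition 4.3, and its definition involves only $\psi$, $\mu$ and $\xi$.

Fix $\theta>0$. Let $\mathcal B(\psi,\mu)$ be the set of $f$ for which $|\mathbb E_D\Phi_\xi(D,f)|>\theta$ for some $\xi$. Since $\beta r=o(\varepsilon^2)$, Proposition 4.3 and (5.2) give
$$\mathbb P_\mu(\mathcal B(\psi,\mu))\le e^{-\beta n}.$$
By Theorem 3.1, a.a.s. $f_\phi\notin\mathcal B(\psi,\mu)$.

Now take the actual $f_\phi$, $\mu$ and $\xi$. The labels of a sample have exactly the law of $y$. By Step 2 and (5.1), the expectation of $\Phi_\xi(D,f_\phi)$ is, up to $o(1)$, the difference between the two probabilities we set out to compare. So this difference is at most $\theta+o(1)$ in absolute value, and $\theta$ was arbitrary. ∎

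**Proposition 5.2.** *For each $k$, the law $p_n$ converges to the uniform law on $\mathcal W_k^h$.*

*Proof.* Pass to a subsequence along which all the laws converge, for every $k$ and $i$. Their limits $p$ and $p^\circ$ are class functions, and $p(w\tau_0)=p^\circ(w)$. Conjugating gives $p(w\tau)=p^\circ(w)$ for every conjugate $\tau$ of $\tau_0$.

Hence $p$ is invariant under right multiplication by a product of two such conjugates. In the $i$-th factor, these products generate the subgroup $\mathcal W_k^0$ of elements whose permutation is even and whose decorations sum to zero. This holds for each $i$. So $p$ is a mixture of uniform measures on cosets of $(\mathcal W_k^0)^h$.

Apply this to samples of size $k'>k$, and take first returns to the first $k$ points. Consider a uniform element of a coset of $\mathcal W_{k'}^0$. Its permutation has density $1\pm\mathrm{sgn}$.

Deleting a point from the cycles takes the density $1+t\,\mathrm{sgn}$ on $S_{j+1}$ to the density $1-t\frac{j-1}{j+1}\mathrm{sgn}$ on $S_j$. So the induced permutation on $k$ points has density $1+t\,\mathrm{sgn}$ with
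$$|t|=\frac{k(k-1)}{k'(k'-1)}.$$

Given the permutation, the decorations are uniform subject to their sum. With probability at least $1-2k/k'$, some cycle avoids the first $k$ points. In that case the $k$ induced decorations are independent and uniform.

Letting $k'\to\infty$ shows that $p$ is uniform. ∎

### 5.2 Proof of Theorem 1.1

For $m\ge2$ and $z\in\mathbf Z/Q$, put
$$Y_{i,z,m}=\sum_{j:\ L_{i,j}\equiv z}(L_{i,j}/n)^m.$$
The expectation of a product of these variables is the probability that each of several specified disjoint groups of sample points lies in a single cycle, whose degree has a specified residue. This event is determined by the first return, since a degree modulo $Q$ is the sum of the decorations around the cycle. By Proposition 5.2, its probability tends to the corresponding probability for a uniform element of $\mathcal W_k^h$.

The cycles of a uniform element of $S_k$ partition $\{1,\dots,k\}$ with the same law as $k$ independent samples from a $\mathrm{PD}(1)$ probability vector [Kin78]. In a uniform element of $\mathcal W_k$, the cycles carry independent uniform residues. So all mixed moments of the $Y_{i,z,m}$ converge to those of the claimed limit.

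These power sums are continuous and separate points on the compact space of $hQ$-tuples of non-increasing non-negative sequences with sum at most $1$. By the Stone–Weierstrass theorem, the ranked normalized lengths in all residue classes converge jointly. The parts of a $\mathrm{PD}(1)$ vector are almost surely positive and distinct, so merging the residue classes gives the theorem. ∎

### 5.3 Proofs of Corollaries 1.2 and 1.3

Apply Theorem 1.1 to $\gamma_0$ with $Q=q$. The parts of $\mathrm{PD}(1)$ have intensity $dX/X$ on $(0,1)$. With probability $w_d$, a part $X$ produces $d$ cycles of normalized length $u=X/d$. At most $1/x$ cycles have length at least $xn$, so the expected counts converge. This proves Corollary 1.2.

The limit vectors in Theorem 1.1 have sum $1$, so the convergence also holds in $\ell^1$. The law $\mathrm{PD}(1)$ has full support among non-increasing probability vectors. Thus the approximation in Corollary 1.3 holds with probability bounded away from zero. A random cover is a.a.s. connected [LS04], and the corollary follows. ∎
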